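# From Hecke algebras back to finite groups: unitary involutive solutions of the Yang–Baxter equation and twists of compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all unitary, involutive, non-degenerate solutions of the Yang–Baxter equation, in every dimension, up to a change of basis. Each is built from a finite group of central type and a matrix of phases. The main step is a proof that a complex reductive group with a minimal Hopf 2-cocycle has a torus as its identity component, which answers a question of Etingof and Gelaki. We also obtain all full multiplicity ergodic actions of compact Lie groups. In particular, SU(n) has no such action on a factor for n ≥ 2. Finally, we decompose the periodic spin chain of every finite brace solution into quasi-periodic XXX chains.

## 1. Introduction

Doikou and Smoktunowicz [DS] use braces to construct representations of the Hecke algebra at $q=1$, quantum groups and integrable spin chains. We find all unitary R-matrices that share the basic properties of their examples. We also treat the spectral problem that they pose.

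A *solution* on a finite-dimensional Hilbert space $V$ is a unitary operator $c$ on $V\otimes V$ such that
$$c^2=1,\qquad c_{12}c_{23}c_{12}=c_{23}c_{12}c_{23}.$$
It is *non-degenerate* if the map
$$c^\sharp:\operatorname{End}V\to\operatorname{End}V,\qquad y\mapsto \operatorname{tr}_1\big((y\otimes 1)c\big)$$
is bijective. Writing $P$ for the flip, this says that a partial transpose of $Pc$ is invertible. Brace solutions have this property [DS, §3.1]. Two solutions are *equivalent* if they are conjugate by $w\otimes w$ for a unitary $w$.

### Results

A *datum* consists of:

1. a finite group $C$ with an irreducible projective unitary representation $\pi$ on $\mathbb C^d$, where $d^2=|C|$ (a pair of *central type*);
2. a unitary representation $V$ of $C$, with an orthogonal decomposition $V=\bigoplus_{i\in I}V_i$ whose summands are permuted by $C$;
3. numbers $q_{ij}\in U(1)$ with $q_{ij}q_{ji}=1$ and $q_{gi,gj}=q_{ij}$ for all $g\in C$.

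Put $P_q(v\otimes w)=q_{ij}\,w\otimes v$ for $v\in V_i$ and $w\in V_j$. Since $\pi$ is the only irreducible projective representation with its multiplier, there is a unitary $U$ on $V\otimes\mathbb C^d$ such that
$$U(1\otimes\pi(g))U^*=g\otimes\pi(g)\qquad(g\in C).\tag{1}$$
By Schur's lemma, there is a unique operator $c$ on $V\otimes V$ with
$$c\otimes 1=(U_{13}U_{23})^*(P_q\otimes 1)\,U_{13}U_{23}.\tag{2}$$

**Theorem A.** *Formula (2) defines a non-degenerate solution. Conversely, every non-degenerate solution on $\mathbb C^n$ is equivalent to one of these, with $|C|$ bounded in terms of $n$.*

Thus in each dimension there are finitely many families of solutions, each parametrized by a compact abelian group of matrices $q$. Brace solutions arise with all $q_{ij}=1$ (§8). The groups $C$ are solvable by [HI], although we do not use this.

Theorem A rests on a result about Drinfeld twists. A *fibre functor* is an exact, faithful, linear monoidal functor $F:\operatorname{Rep}G\to\operatorname{Vec}$, not necessarily symmetric. It is *classical* if it preserves dimensions. For a complex reductive group $G$, classical fibre functors correspond to Hopf 2-cocycles on $\mathcal O(G)$. The cocycle is *minimal* if the cotriangular form of the twisted Hopf algebra is nondegenerate.

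**Theorem B.** *If a complex reductive group $G$, possibly disconnected, has a minimal Hopf 2-cocycle, then its identity component $G^\circ$ is a torus.*

For a compact group $G$, unitary fibre functors correspond bijectively to classes of unitary dual 2-cocycles. They also correspond to ergodic actions on von Neumann algebras that have *full multiplicity*, meaning that each irreducible $W$ occurs $\dim W$ times [NT, §1].

Let $T\subset G$ be a torus, and let $(C,\pi)$ be a pair of central type with $C\subset G$ normalizing $T$. Let $\theta$ be a $C$-invariant real alternating form on the character lattice $\hat T$. Let $e^{\mathrm i\theta}$ act on a tensor product of weight spaces $W_\lambda\otimes X_\mu$ by $e^{\mathrm i\theta(\lambda,\mu)}$. Then
$$F(W)=(W\otimes \operatorname{Mat}_d)^C,\qquad \xi\otimes\eta\mapsto e^{\mathrm i\theta}\,\xi_{13}\eta_{23}\tag{3}$$
is a unitary fibre functor, where $C$ acts on $\operatorname{Mat}_d$ by $\operatorname{Ad}\pi$.

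**Theorem C.**

1. *Every unitary fibre functor on the representation category of a compact Lie group is unitarily isomorphic to one of the form (3).*
2. *If an arbitrary compact group $G$ has a full multiplicity ergodic action on a factor, then $G^\circ$ is abelian.*

Finally, as in [DS], put
$$R(u)=P(1+uc),\qquad \mathsf T(u)=R_{0N}(u)\cdots R_{01}(u),\qquad \mathfrak t(u)=\operatorname{tr}_0\mathsf T(u).$$
Let $R^q$ and $\mathsf T^q$ denote the same objects for $P_q$.

**Theorem D.** *For the solution (2), a unitary independent of $u$ gives*
$$\mathfrak t(u)\cong\bigoplus_{g}\operatorname{tr}_0\big(g_0\,\mathsf T^q(u)\big)\Big|_{\mathcal H_g}.$$
*Here $g$ runs over representatives of the conjugacy classes of $C$. The space $\mathcal H_g$ consists of the $v\in V^{\otimes N}$ such that $v\otimes\pi(g)$ is fixed by the centralizer of $g$ in $C$.*

For brace solutions, $R^q(u)=u+P$. Every summand is then a symmetry sector of the $\mathfrak{gl}_n$ XXX chain with boundary twist $g$, to which the usual nested Bethe ansatz applies.

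### Previous results

*Solutions.* Set-theoretic involutive solutions are described by bijective cocycles and braces [ESS, R], and are twists of the flip (see [D]). For general matrices, a full classification was known only in dimension two [H]. Lechner, Pennig and Wood [LPW] classified unitary involutive solutions up to equivalence of the associated symmetric group representations. That relation is much coarser than ours: it identifies every brace solution with the flip. Galindo and Rowell [GR] have recently proposed a conjectural classification of unitary Yang–Baxter operators up to scalars and change of basis.

*Twists.* Twists of finite groups were classified by Movshev [M] and Etingof–Gelaki [EG2]. Theorem B answers [EG3, Question 7.2]. The best previous results are those of Gelaki [G]. He proved the statement for cocycles lying in a regular family with the trivial cocycle, and he classified cocycles when $G^\circ$ is already a torus.

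*Ergodic actions.* Høegh-Krohn, Landstad and Størmer [HLS] asked whether a simple compact group can act ergodically on a II₁ factor. Wassermann settled SU(2) [W], and made full multiplicity computations for a few other groups of small rank. Neshveyev and Tuset [NT, §1] survey this work and ask whether a connected compact group with a full multiplicity ergodic action on a factor must be abelian. Theorem C(2) answers that question.

*Spin chains.* For Lyubashenko solutions, an equivalence with twisted chains appears in [DPR].

### Scope

Different data can give equivalent solutions, and we do not enumerate the groups of central type. Ergodic actions without full multiplicity are not treated.

Non-degeneracy cannot be dropped from Theorem A. On $V_1\oplus V_2$, let $c$ be the identity on each $V_i\otimes V_i$, an arbitrary unitary $V_1\otimes V_2\to V_2\otimes V_1$, and its inverse on $V_2\otimes V_1$. This is always a solution.

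To prove Theorem B we reduce modulo $p$. Over a finite field, two Frobenius twists of the standard representation must have the same R-matrix. This forces the fibre functor to factor through a finite group scheme of central type. We then show that such group schemes cannot approximate a reductive group with nonabelian identity component.

## 2. Galois objects

Let $G$ be an affine group scheme over a field $k$. A *Galois object* is a nonzero $G$-algebra $B$ for which the Galois map
$$B\otimes B\to B\otimes\mathcal O(G),\qquad a\otimes b\mapsto ab_{(0)}\otimes b_{(1)}$$
is bijective. We use two standard theorems, due to Ulbrich and Schneider [U, S].

* Fibre functors correspond to Galois objects by $F_B(W)=(W\otimes B)^G$. The monoidal structure is multiplication in $B$, and $B^G=k$.
* For every equivariant right $B$-module $N$, the map $N^G\otimes B\to N$ is bijective. In particular, $B$ has no nonzero proper $G$-stable right ideal.

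Write $F=F_B$. The inclusion $F(W)\subset W\otimes B$ is therefore an invertible matrix $U_W\in\operatorname{Hom}(F(W),W)\otimes B$. These matrices are natural in $W$, satisfy $U_{W\otimes X}=(U_W)_1(U_X)_2$, and their entries span $B$. If $G\subset GL(V)$, exactness of $F$ shows that the entries of $U_{V\oplus V^*}$ generate $B$.

Define
$$R_{W,X}=\mathrm{flip}\circ F(P_{W,X})\in GL(F(W)\otimes F(X)).$$
Naturality gives
$$(U_W)_1(U_X)_2=(U_X)_2(U_W)_1R_{W,X}.\tag{4}$$
A *slice* of $R_{W,X}$ is an operator $(\mathrm{id}\otimes\omega)(R_{W,X})$ on $F(W)$, where $\omega$ is a linear functional. For each submodule $W'\subset W$, the subspace $F(W')$ is stable under all slices.

The $R_{W,X}$ are the matrices of the cotriangular form. So for complex reductive $G$, minimality has the following meaning.

**(Min)** If $W=\bigoplus_j W_j$ is a finite sum of pairwise non-isomorphic irreducibles, then the slices of the $R_{W,X}$, as $X$ varies, span $\bigoplus_j\operatorname{End}F(W_j)$.

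**Lemma 1.** *Let $\phi:F(W)\to F(W')$ satisfy $R_{W',X}\phi_1=\phi_1R_{W,X}$ for a family of representations $X$ such that the entries of the $U_X$ generate $B$. Then $y=U_{W'}\phi U_W^{-1}$ belongs to $(\operatorname{Hom}(W,W')\otimes Z(B))^G$.*

*Proof.* Invariance is clear. By (4),
$$(U_X)_2^{-1}y_1(U_X)_2=(U_{W'})_1R_{W',X}\,\phi_1\,R_{W,X}^{-1}(U_W)_1^{-1}=y_1.$$
So the entries of $y$ commute with generators of $B$. ∎

**Lemma 2.** *Let $G=GL_n$ over an algebraically closed field $K$, let $B$ be a Galois object, and let $H\subset G$ be a finite subgroup scheme. Suppose we are given an equivariant algebra map $\mathcal O(G/H)\to Z(B)$. Then the fibre $M$ of $B$ at the base point is an $H$-Galois object of dimension $|H|=\dim\mathcal O(H)$. The quotient map identifies $F_B$ with $F_M\circ\operatorname{Res}$.*

*Proof.* Taking the fibre is an equivalence from equivariant quasi-coherent sheaves on the affine variety $G/H$ to $H$-modules. Hence $(W\otimes B)^G=(W\otimes M)^H$, and in particular $M^H=K$.

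The Galois map of $M$ is a quotient of that of $B$, so it is surjective. For a finite-dimensional Hopf algebra, surjectivity of the Galois map implies that the algebra is finite and Galois over its invariants [KT]. Comparing dimensions gives $\dim M=|H|$. ∎

We say that a finite group scheme over $K$ is *of central type* if it has a Galois object that is a matrix algebra.

## 3. Fibre functors over finite fields

**Proposition 3.** *Let $k$ be a finite field with algebraic closure $K$. Let $B_k$ be the Galois object of a classical fibre functor $F$ on $\operatorname{Rep}GL_{n,k}$. Put $B=B_k\otimes K$ and $Z=Z(B)$. Then $\operatorname{Spec}Z$ is a single reduced $GL_n$-orbit with finite stabilizers. The fibre of $B$ at any $K$-point is a matrix algebra, and is a Galois object for the stabilizer of that point.*

*Proof.* Let $p=\operatorname{char}k$, let $V$ be the standard representation, and put $X=V\oplus V^*$. Let $V^{(a)}$ be the Frobenius twist given by $g\mapsto g^{(a)}=(g_{ij}^{p^a})$.

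Every $F(V^{(a)})$ has dimension $n$. After choosing bases, all the matrices $R_{V^{(a)},X}$ lie in the finite set $GL_{2n^2}(k)$. So two of them coincide, say for $a<b$.

Apply Lemma 1 to the resulting isomorphism $F(V^{(a)})\to F(V^{(b)})$. We obtain an element of $GL_n(Z)$, that is, a morphism $\operatorname{Spec}Z\to GL_n$. It is equivariant for the action
$$g\cdot y=g^{(b)}\,y\,(g^{(a)})^{-1}$$
on the target. This action is transitive by Lang's theorem. The stabilizer of $1$ is the finite group scheme defined by $g^{(a)}=g^{(b)}$. By Lemma 2, $B$ has a nonzero finite-dimensional quotient. Hence there is a surjection $\rho:B\to\operatorname{Mat}_d(K)$ for some $d$.

The intersection of the translates of $\ker\rho$ is a proper stable ideal, so it is zero. Thus $B$ satisfies all polynomial identities of $d\times d$ matrices. If $d>1$, the values of the standard polynomial of degree $2d-2$ generate a nonzero stable ideal, which must be $B$. So no nonzero quotient of $B$ satisfies the identities of $(d-1)\times(d-1)$ matrices. By the Artin–Procesi theorem [Ro, §6.1], these two properties imply that $B$ is Azumaya of rank $d^2$ over $Z$.

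Since $B$ is a finitely generated algebra, so is $Z$, by the Artin–Tate lemma. Ideals of $Z$ correspond to ideals of $B$, so $Z$ has no nonzero proper stable ideal. Applying this to the nilradical and to the ideal of a closed orbit shows that $\operatorname{Spec}Z$ is a reduced orbit. Its stabilizers are finite because of the morphism constructed above. Lemma 2 finishes the proof. ∎

## 4. Reduction modulo p

Let $\mathcal T_{\mathbb Z}$ be the category whose objects are finite direct sums of tensor products of copies of $V=\mathbb Z^n$ and $V^*$. Its morphisms are the linear maps generated, under sums, compositions and tensor products, by flips, evaluations and coevaluations.

For every field $k$, the category $\mathcal T_k=\mathcal T_{\mathbb Z}\otimes k$ is a full subcategory of $\operatorname{Rep}GL_{n,k}$. Indeed, these maps span all intertwiners [DP]. The dimensions of the intertwiner spaces do not depend on $k$, since the objects are tilting modules.

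Let $F$ be a classical fibre functor on $\operatorname{Rep}GL_n(\mathbb C)$, and choose bases of $F(V)$ and $F(V^*)$. Since $\mathcal T_{\mathbb Z}$ has finitely many generators, $F$ is given on it by matrices over a finitely generated ring $\Lambda\subset\mathbb C$. We assume that $2$ and $n!$ are invertible in $\Lambda$.

The residue field $k$ at any maximal ideal of $\Lambda$ is finite, of odd characteristic $p>n$. Reduction gives a $k$-linear monoidal functor $\bar F:\mathcal T_k\to\operatorname{Vec}_k$.

**Lemma 4.** *The functor $\bar F$ extends to a classical fibre functor on $\operatorname{Rep}GL_{n,k}$.*

The use of Steinberg modules in the proof follows [CEH]. For tilting modules see [J, II.E].

*Proof.* Since $p>n$, every $\wedge^iV$ is a summand of $V^{\otimes i}$. So the idempotent completion of $\mathcal T_k$ is the category $\mathrm{Tilt}$ of tilting modules. These modules generate the bounded derived category and have no higher extensions between them. Hence $K^b(\mathrm{Tilt})\to D^b(\operatorname{Rep}GL_{n,k})$ is a monoidal equivalence. It follows that $\bar F$ extends to a monoidal triangulated functor
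$$\mathbb F:D^b(\operatorname{Rep}GL_{n,k})\to D^b(\operatorname{Vec}_k).$$

An idempotent matrix keeps its rank under reduction, so $\dim\bar F(\wedge^iV)=\binom ni$. The exterior powers and $\det^{-1}$ generate the Grothendieck ring. Therefore $\mathbb F(W)$ has Euler characteristic $\dim W$ for every module $W$.

Given $W$, the product $W\otimes\mathrm{St}_r$ with the $r$th Steinberg module is tilting for large $r$. Indeed, the tensor identity and Kempf vanishing give good filtrations of it and of its dual. The module $\mathrm{St}_r$ is itself tilting, and $\bar F(\mathrm{St}_r)\neq0$ by the previous paragraph. The isomorphism
$$\mathbb F(W)\otimes\bar F(\mathrm{St}_r)\cong\bar F(W\otimes \mathrm{St}_r)$$
now shows that $\mathbb F(W)$ is concentrated in degree zero. So $H^0\mathbb F$ is exact, monoidal and dimension-preserving. ∎

Below, "sufficiently large $\Lambda$" means any finitely generated subring of $\mathbb C$ containing a suitable finite set. A bar denotes reduction, and $K$ is the algebraic closure of the residue field. For a closed subgroup $G\subset GL_n(\mathbb C)$, we fix a model over $\Lambda$ and write $G_K$ for its fibre.

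**Proposition 5.** *Let $G\subset GL_n(\mathbb C)$ be reductive, with a minimal classical fibre functor $F$. Let $Y\in\mathcal T_{\mathbb C}$. Let $e_j\in\operatorname{End}_G(Y)$ be orthogonal idempotents whose images are irreducible and pairwise non-isomorphic.*

*For sufficiently large $\Lambda$ and any maximal ideal of $\Lambda$, there is a finite subgroup scheme $H\subset G_K$ of central type such that every $H$-submodule of $\bigoplus_j\bar e_jY_K$ is a sum of some of the $\bar e_jY_K$.*

*Proof.* Since $GL_n/G$ is affine, there are $W\in\mathcal T_{\mathbb C}$ and a vector $t\in W$ with closed orbit and stabilizer $G$. Append the vectors $e_j\in Y\otimes Y^*$ as further components of $t$. The stabilizer is unchanged. The new orbit is the graph of a morphism on the old one, so it is still closed.

The ideal of this orbit is generated by a finite-dimensional $GL_n$-module. So the orbit is the zero set of an equivariant polynomial map
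$$\Phi(w)=\sum_i\phi_i(w^{\otimes i}),$$
where the $\phi_i$ are morphisms of $\mathcal T_{\mathbb C}$.

Regard $t$ as a morphism $\mathbb C\to W$ in $\operatorname{Rep}G$. Put $\tau=F(t)\in F(W)$ and $\epsilon_j=F(e_j)$. Then:

(a) $\sum_iF(\phi_i)(\tau^{\otimes i})=0$.

(b) $R_{W,X}(\tau\otimes x)=\tau\otimes x$ for $X=V\oplus V^*$ and all $x\in F(X)$.

(c) For every $j$ and every matrix unit $m$ of $\operatorname{End}F(Y)$, we have $\epsilon_jm\epsilon_j=a\sum_l\epsilon_l$, where $a$ is a linear combination of slices of operators $R_{Y,X'}$ with $X'\in\mathcal T_{\mathbb C}$.

Statements (a) and (b) follow from functoriality. Statement (c) follows from (Min), because every $G$-module is a summand of an object of $\mathcal T_{\mathbb C}$.

Choose $\Lambda$ so that these finitely many identities hold over $\Lambda$, and so that the model of $G$ is the stabilizer of $t$. By Chevalley's constructibility theorem, we may also assume that the orbit map $GL_n\to\Phi^{-1}(0)$ is surjective in every geometric fibre.

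Apply Lemma 4 to $F\circ\operatorname{Res}$, and let $B$ and $Z$ be as in Proposition 3. By (b) and Lemma 1, the element $\bar\tau\in(W_K\otimes B)^{GL_n}$ has central entries. It is therefore an equivariant morphism $\operatorname{Spec}Z\to W_K$. By (a), it takes values in the orbit of $\bar t$.

Choose a point that maps to $\bar t$. Let $H$ be its stabilizer and $M$ the fibre of $B$ there. Then $H\subset G_K$, and $H$ is of central type by Proposition 3.

Under the identification $F_B=F_M\circ\operatorname{Res}$, we have $\bar\tau=F_M(\bar t)$. Each $e_j$ is recovered from $t$ by a projection and an evaluation, so $\bar\epsilon_j=F_M(\bar e_j)$.

Let $Y'$ be an $H$-submodule of $\bigoplus_j\bar e_jY_K$. The space $F_M(Y')$ is stable under slices. By (c), it is a sum of some of the $F_M(\bar e_jY_K)$. Since $F_M$ is exact and faithful, $Y'$ is the corresponding sum. ∎

## 5. Proof of Theorem B

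**Lemma 6.** *Let $H$ be a finite group scheme of central type over an algebraically closed field $K$ of characteristic $p>2$.*

1. *$\operatorname{Lie}H$ has no nonzero $H$-stable subalgebra whose own Killing form is nondegenerate.*
2. *If $N$ is an étale normal subgroup of $H$, then $[N,N]$ has order prime to $p$.*

*Proof.* Let $M=\operatorname{Mat}_d(K)$ be an $H$-Galois object, so that $|H|=d^2$. Pull back $GL_d\to PGL_d$ along the action $H\to PGL_d$. This gives a central extension $\tilde H$ of $H$ by $\mathbb G_m$, with a representation $\rho$ on $K^d$. Since $H$ is finite, $\tilde H\cong H\times\mathbb G_m$ as a $\mathbb G_m$-torsor. So the space $\mathcal L\subset\mathcal O(\tilde H)$ of functions of $\mathbb G_m$-degree one has dimension $d^2$.

The representation $\rho$ is irreducible, because $M$ has no nonzero proper stable right ideal. Its $d^2$ matrix coefficients are thus linearly independent, and so they span $\mathcal L$. Consequently:

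**(†)** A linear functional on $\mathcal O(\tilde H)$ that acts as zero on $K^d$ vanishes on $\mathcal L$.

(1) Suppose that $\mathfrak a$ is such a subalgebra, and let $x_i,x^i$ be dual bases for its Killing form. The tensor $\sum x_i\otimes x^i$ is symmetric and $H$-invariant, and $\sum_i[x_i,[x^i,x]]=x$ for $x\in\mathfrak a$.

For $x,y\in\mathfrak a$, let $\{x,y\}\in\operatorname{Lie}\tilde H$ be the bracket of any lifts of $x$ and $y$. Then $\sigma(x)=\sum_i\{x_i,[x^i,x]\}$ is an $H$-equivariant linear lifting of $\mathfrak a$.

Form $\Omega=\sum_i\sigma(x_i)\sigma(x^i)$ in the convolution algebra of functionals on $\mathcal O(\tilde H)$. It acts on $K^d$ by an element of $M^H=K$. By (†), it agrees on $\mathcal L$ with a multiple of evaluation at the identity.

Take $f,f'\in\mathcal O(H)$ vanishing at the identity, and $s\in\mathcal L$ with $s(1)=1$. The Leibniz rule gives
$$0=\Omega(ff's)=2\sum_i x_i(f)\,x^i(f').$$
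Since $f$ and $f'$ are arbitrary, $\sum x_i\otimes x^i=0$. This is a contradiction.

(2) The connected group scheme $H^\circ$ centralizes the étale group $N$. Choose lifts $\tilde x\in\tilde H(K)$ of the elements $x\in N$. Then $H^\circ$ acts on the line $K\rho(\tilde x)$ by a character that depends multiplicatively on $x$. This character is trivial for $x\in N'=[N,N]$.

By (†), the $\rho(\tilde x)$ with $x\in N'$ are linearly independent. They span a twisted group algebra $D$ of $N'$. Its radical $\mathfrak r$ is fixed by $H^\circ$ and stable under $H(K)$, so it is $H$-stable. Since $\mathfrak r$ is nilpotent, $\mathfrak rM$ is a proper stable right ideal. Hence $\mathfrak r=0$.

Let $\Pi$ be a Sylow $p$-subgroup of $N'$. The cocycle of $D$ is cohomologically trivial on $\Pi$, because $K^\times$ is uniquely $p$-divisible. So $D$ contains the group algebra $K\Pi$, is free over it, and has it as a bimodule summand.

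Since $D$ is semisimple, $D\otimes_{K\Pi}K$ is projective over $D$, hence over $K\Pi$. It has the trivial $K\Pi$-module as a summand. That module is therefore projective, which forces $\Pi=1$. ∎

We use the following theorem of Larsen and Pink [LP, Theorem 0.2]. There is a constant $J(n)$, independent of $p$, such that every finite subgroup $\Gamma\subset GL_n(K)$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ with these properties:

* $[\Gamma:\Gamma_1]\le J(n)$;
* $\Gamma_1/\Gamma_2$ is a possibly empty product of finite simple groups of Lie type in characteristic $p$;
* $\Gamma_2/\Gamma_3$ is abelian, and $\Gamma_3$ is a $p$-group.

*Proof of Theorem B.* Embed $G$ in $GL_n$ and put $h=|G/G^\circ|$. Suppose that $S=[G^\circ,G^\circ]$ is nontrivial.

Write $\operatorname{Lie}S=\mathfrak s_1\oplus\dots\oplus\mathfrak s_m$ as the sum of its minimal $G$-stable ideals. These are pairwise non-isomorphic irreducible submodules of $V\otimes V^*$. Since $S\ne1$, there is also an irreducible $G$-module $W$ with
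$$\dim W>\max\big(hJ(n),\dim S\big).$$

Apply Proposition 5 to idempotents with images $\mathfrak s_1,\dots,\mathfrak s_m,W$. Take $\Lambda$ large enough that the following properties persist in every fibre:

* $G^\circ_K$ is an open and closed subgroup of index $h$ in $G_K$;
* $S_K$ is normal in $G_K$, and the commutator morphism of $G_K^\circ$ factors through $S_K$;
* $\operatorname{Lie}S_K=\bigoplus_j\bar{\mathfrak s}_j$, and each $\bar{\mathfrak s}_j$ is a subalgebra with nondegenerate Killing form.

We obtain $H\subset G_K$ of central type for which $\bar W$ is irreducible.

Put $N=H\cap S_K$. Its Lie algebra is an $H$-submodule of $\bigoplus_j\bar{\mathfrak s}_j$, hence a sum of some of the $\bar{\mathfrak s}_j$. By Lemma 6(1) it is zero, so $N$ is étale.

The commutator morphism of $H_1=H\cap G_K^\circ$ takes values in $N$. It is therefore constant on connected components, which shows that $H^\circ$ is central in $H_1$.

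Let $\Gamma=H_1(K)$. Then $[\Gamma,\Gamma]\subset N$, so by Lemma 6(2) the second derived subgroup of $\Gamma$ has order prime to $p$. Finite simple groups of Lie type in characteristic $p$ are perfect and have order divisible by $p$. Hence $\Gamma_1=\Gamma_2$ in the Larsen–Pink filtration.

The space $\bar W^{\Gamma_3}$ is nonzero. The commutative group scheme $H^\circ\times(\Gamma_1/\Gamma_3)$ acts on it, and so stabilizes a line. That line has at most $hJ(n)$ translates under $H(K)$, each stable under $H^\circ$. Their span is a nonzero proper $H$-submodule of $\bar W$. This is a contradiction. ∎

## 6. Compact groups

We recall the following facts from [NT, §1]. A unitary fibre functor $F$ for a compact group $G$ is classical. Its Galois object $B$ is the weakly dense $*$-algebra of $G$-finite elements in the associated von Neumann algebra, and the matrices $U_W$ are unitary. The action is induced from a full multiplicity ergodic action of a closed subgroup $H$ on a factor. We call $H$ the *support*. Thus $F=F_H\circ\operatorname{Res}$, and the Galois object of $F_H$ is a quotient of $B$.

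We also use a form of Jordan's theorem. After enlarging $J(n)$:

**(J)** A closed subgroup $H\subset U(n)$ with abelian identity component has a closed abelian normal subgroup of index at most $J(n)$.

Indeed, $H=H^\circ\Delta$ for a finite subgroup $\Delta$. Apply the Jordan–Schur theorem to the dense, locally finite subgroup $(H^\circ)_{\rm tors}\Delta$, and take closures.

**Lemma 7.** *If the von Neumann algebra of $F$ is a factor, then (Min) holds. Consequently, for a compact Lie group, the identity component of the support of any unitary fibre functor is a torus.*

*Proof.* Fix $W$. The slices of all the $R_{W,X}$ span a unital algebra $\mathcal A$, since $R_{W,X\otimes X'}=(R_{W,X'})_{13}(R_{W,X})_{12}$. This is a $*$-algebra, because $R_{W,X}^*=R_{W,X}^{-1}$ is a polynomial in $R_{W,X}$.

Since $Z(B)=\mathbb C$, Lemma 1 shows that the commutant of $\mathcal A$ is $F(\operatorname{End}_GW)$. The double commutant theorem gives (Min). For the last statement, apply Theorem B to the complexification of the support. ∎

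The next proposition treats groups whose identity component is a torus. Cocycles for such groups are described by different data in [G].

**Proposition 8.** *Let $G$ be a compact Lie group whose identity component $T$ is a torus of dimension $r$, and put $s=|G/T|$. Let $F$ be a unitary fibre functor with $Z(B)^T=\mathbb C$. Then $F$ has the form (3), with $\theta$ invariant under $G$ and $d\le s^{r+2}$.*

*Proof.* Decompose $B=\bigoplus_{\lambda\in\hat T}B_\lambda$ into weight spaces. By full multiplicity, each $B_\lambda$ has dimension $s$. In particular, $B_0$ is a finite-dimensional C\*-algebra.

For each $\nu\in\hat T$, a row of a suitable $U_W$ gives elements $b_j\in B_\nu$ with $\sum_j b_jb_j^*=1$. So $B$ is strongly graded, and each $B_\nu$ is an invertible $B_0$-bimodule.

Let $D=\bigoplus_\lambda D_\lambda$ be the centralizer of $B_0$ in $B$. For $x\in D$, the element $\alpha_\nu(x)=\sum_j b_jxb_j^*$ is characterized by
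$$\alpha_\nu(x)\,b=b\,x\qquad(b\in B_\nu).$$
This characterization shows that $\alpha$ is an action of $\hat T$ on $D$ by degree-preserving automorphisms. It also shows that fixed points of $\alpha$ are central in $B$.

Since $Z(B)^T=\mathbb C$, the action $\alpha$ is transitive on the minimal central projections $e$ of $B_0$. The kernel $L$ of this permutation action is a $G$-stable sublattice of $\hat T$, of index at most $s$.

For $\lambda\in L$, the space $eB_\lambda=B_\lambda e$ is an invertible bimodule over the matrix algebra $eB_0$. Hence $eD_\lambda$ is a line, spanned by a unitary of $eBe$. There is therefore an alternating bicharacter $\beta_e:L\times L\to U(1)$ such that
$$xy=\beta_e(\lambda,\mu)\,yx\qquad(x\in eD_\lambda,\ y\in eD_\mu).$$
By transitivity of $\alpha$, the bicharacter $\beta=\beta_e$ does not depend on $e$. Since $G$ permutes the projections $e$, it follows that $\beta$ is $G$-invariant.

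Write $\beta=e^{2\mathrm i\theta_0}$ with $\theta_0$ a real alternating form on $\hat T$. Let $\theta$ be the average of $\theta_0$ over $G/T$. Then $\beta^s=e^{2\mathrm is\theta}$ on $L$, so $\beta=e^{2\mathrm i\theta}$ on $sL$.

Let $F'$ be $F$ with its monoidal structure composed with $F(e^{-\mathrm i\theta})$. This is a unitary fibre functor. Its Galois object $B'$ is the space $B$ with the product
$$x\star y=e^{-\mathrm i\theta(\lambda,\mu)}xy\qquad(x\in B_\lambda,\ y\in B_\mu).$$

Choose a basis $\lambda_1,\dots,\lambda_r$ of $sL$ and a unitary in each $D_{\lambda_j}$. These unitaries commute in $B'$. With their inverses they generate a Laurent polynomial ring, over which $B'$ is a free right module of rank
$$\ell=s\,[\hat T:sL]\le s^{r+2}.$$
So $B'$ embeds in the $\ell\times\ell$ matrices over a commutative ring, and satisfies the standard identity of degree $2\ell$.

Let $C$ be the support of $F'$. The corresponding factor is the weak closure of a quotient of $B'$, so it satisfies the same multilinear identity. It is therefore $\operatorname{Mat}_d$ for some $d\le\ell$. The action of $C$ is $\operatorname{Ad}\pi$ for an irreducible projective representation $\pi$, and full multiplicity gives $|C|=d^2$. Restoring $e^{\mathrm i\theta}$ gives (3). ∎

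*Proof of Theorem C.* Part (1) follows by applying Lemma 7 and Proposition 8 to the support.

For (2), let $Q\subset U(n)$ be a Lie quotient of $G$, and let $W$ be an irreducible representation of $Q$. By Lemma 7, the slices of a single $R_{W,X}$ span $\operatorname{End}F(W)$. Choose a Lie quotient $G'$ of $G$ through which both $Q$ and $X$ factor. Let $H$ be the support of the restriction of $F$ to $\operatorname{Rep}G'$.

Submodules give subspaces stable under slices, so $W$ is irreducible for $H$. By Lemma 7 and (J), the image of $H$ in $Q$ has an abelian subgroup of index at most $J(n)$. Thus $\dim W\le J(n)$ for every irreducible $W$, and so $Q^\circ$ is abelian. Since Lie quotients separate the points of $G$, the group $G^\circ$ is abelian. ∎

## 7. Proof of Theorem A

First take a datum, and let $F$ be the functor (3) on $\operatorname{Rep}C$ with $\theta=0$. The columns of $U$ identify $F(V)$ with $V$, and (2) says that $c=F(P_q)$. So $c$ is a solution.

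Viewed as a map $V^*\otimes V\to V\otimes V^*$,
$$c^\sharp=(\mathrm{ev}\otimes1\otimes1)(1\otimes c\otimes1)(1\otimes1\otimes\mathrm{coev}).$$
Monoidal functors preserve this construction, and $P_q^\sharp$ is invertible. Hence $c$ is non-degenerate.

Conversely, let $c$ be a non-degenerate solution on an $n$-dimensional Hilbert space $E$. All norms below are Hilbert–Schmidt norms.

**Step 1: $c^\sharp$ is unitary.** This step uses standard partial trace techniques; compare [LPW].

The transpose of $c^\sharp$ for the trace form is $x\mapsto\operatorname{tr}_2(x_2c)$. It is bijective, so there is $z$ with $\operatorname{tr}_2(z_2c)=1$. Equivalently, $\operatorname{tr}(z\,c^\sharp(y))=\operatorname{tr}y$ for all $y$.

Multiply the braid relation by $y_1z_3$ and take the trace over the first and third factors. With $x=c^\sharp(y)$, we get
$$\operatorname{tr}_2(z_2\,c\,x_1c)=\operatorname{tr}(zx)\,1\qquad(x\in\operatorname{End}E).\tag{5}$$
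Put $x=z^*$ and take the trace. The inner product of $z_2$ and $cz_1c$ is then $n\|z\|^2$, which is also the squared norm of each. Hence
$$cz_1c=z_2.\tag{6}$$

It follows that $\operatorname{tr}_2(c)\,z=1$, so $z$ is invertible and self-adjoint. Now (5) and (6) give $\operatorname{tr}_2(cx_1c)=\operatorname{tr}(x)1$ for all $x$. In coordinates this reads
$$\sum_{j,l}c_{ij,kl}\,\overline{c_{i'j,k'l}}=\delta_{ii'}\delta_{kk'},$$
which says that $c^\sharp$ is unitary. Its transpose sends $z$ to $1$ and $1$ to $z^{-1}$. Thus $\operatorname{tr}z^2=\operatorname{tr}z^{-2}=n$, and so $z^2=1$.

Let $E_\pm$ be the eigenspaces of $z$, and put
$$\varsigma(z)=\tfrac12(1+z_1+z_2-z_1z_2).$$
This operator is $-1$ on $E_-\otimes E_-$ and $1$ on the other three blocks. By (6), $c$ maps $E_a\otimes E_b$ to $E_b\otimes E_a$. Therefore $c_+=c\,\varsigma(z)$ is a solution, and $\operatorname{tr}_2c_+=\operatorname{tr}_2(c)z=1$.

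The matrix of $c_+^\sharp$ differs from that of $c^\sharp$ by signs of columns, so it is unitary. The operator $c_+^\sharp(1)$ has trace $n$ and squared norm $n$. Hence $c_+^\sharp(1)=1$.

**Step 2: a fibre functor.** By [BCNR, Theorem 1.1], the oriented Brauer category is generated as a monoidal category by a crossing, an evaluation and a coevaluation. Its relations are involutivity, the braid relation, the zigzag identities, and invertibility of the rotated crossing.

Sending the crossing to $c_+$, and the other generators to the standard evaluation and coevaluation, therefore defines a monoidal functor $\Psi$ to Hilbert spaces. Since $c_+^\sharp$ is unitary and fixes $1$, the functor $\Psi$ takes reflection of diagrams to the adjoint. Let $\Psi_0$ be the corresponding functor for the flip on $V=\mathbb C^n$.

For any morphism $f$, the number $\|\Psi(f)\|^2$ is computed by closing the diagrams in $f^*f$ and giving each loop the value $n$. The same holds for $\Psi_0$, so the two functors have the same kernel. By the first fundamental theorem of invariant theory, $\Psi_0$ is full as a functor to $\operatorname{Rep}U(n)$.

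Passing to direct sums and summands, we obtain a unitary fibre functor $F$ on $\operatorname{Rep}U(n)$ with $F(V)=E$ and $F(P)=c_+$.

**Step 3: the datum.** Let $H$ be the support of $F$. By (6) and the formula for $c_+^\sharp$, the operator $z_1$ commutes with $R_{V,V}$ and $R_{V,V^*}$. The Galois object of $F_H$ has trivial centre. So Lemma 1 gives $z=F_H(\zeta)$ for a self-adjoint involution $\zeta\in\operatorname{End}_HV$. Thus $c=F_H(P\varsigma(\zeta))$.

By Lemma 7 and (J), $H$ has an abelian normal subgroup $A$ of index at most $J(n)$. Let $V=\bigoplus_iV_i$ be the joint eigenspace decomposition for $A$ and $\zeta$. The group $H$ permutes the summands.

Let $T$ be the torus of unitaries that are scalar on each $V_i$, and put $G=TH$. Then $G^\circ=T$, $|G/T|\le J(n)$, and $\zeta$ commutes with $G$.

The Galois object of $F_H\circ\operatorname{Res}^G_H$ is induced from $H$, so its centre consists of functions on $G/H$. Since $T$ is transitive on $G/H$, Proposition 8 applies. It provides $C$, $\pi$ and $\theta$, with $d\le J(n)^{n+2}$.

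By (3), the solution $c$ is equivalent to (2) with
$$P_q=e^{-\mathrm i\theta}P\,\varsigma(\zeta)\,e^{\mathrm i\theta}.$$
Explicitly, $q_{ij}=\pm e^{2\mathrm i\theta(\lambda_i,\lambda_j)}$, where $\lambda_i$ is the weight of $V_i$. The sign is negative exactly when $\zeta=-1$ on both $V_i$ and $V_j$. These numbers satisfy the conditions for a datum. ∎

## 8. Braces and spin chains

Every finite non-degenerate involutive set-theoretic solution $(X,\check r)$ embeds in a finite brace $(A,+,\circ)$, with $X$ stable under all the maps $\sigma_a(b)=a\circ b-a$. One can take the structure brace $\mathbb Z^X$ modulo a suitable multiple of itself [ESS, R].

Following Etingof and Gelaki [EG1], let $\hat A$ be the character group of $(A,+)$, and put $C=\hat A\rtimes(A,\circ)$. Define $\pi$ on $\mathbb CA$, and a representation on $V=\mathbb CX$, by
$$\pi(\chi)e_b=\chi(b)e_b,\qquad \pi(a)e_b=e_{a\circ b},\qquad \chi e_x=\chi(x)^{-1}e_x,\qquad a\,e_x=e_{\sigma_a(x)}.$$
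Then $(C,\pi)$ is of central type, and
$$U(e_x\otimes e_b)=e_{\sigma_b(x)}\otimes e_{b\circ x}$$
satisfies (1). We have
$$U_{13}U_{23}(e_x\otimes e_y\otimes e_0)=e_{\sigma_y(x)}\otimes e_y\otimes e_{y\circ x}.$$
Hence (2), with all $q_{ij}=1$, gives $c=P\check rP$. Starting instead from the set-theoretic solution $P\check rP$ gives $\check r$. So Theorem D applies, with $R^q(u)=u+P$, to the chain of every finite brace solution.

*Proof of Theorem D.* Regard $U$ as a matrix with entries $U_{ab}\in M=\operatorname{Mat}_d$. The product $\mathbf U=U_1\cdots U_N$ is a unitary from $V^{\otimes N}$ onto $(V^{\otimes N}\otimes M)^C$, where $M$ carries the normalized trace inner product.

By (2), we have $R^q_{0j}U_0U_j=U_jU_0R_{0j}$. Iterating gives $\mathsf T^qU_0\mathbf U=\mathbf UU_0\mathsf T$. In components on the auxiliary space, this is
$$\sum_b\mathsf T^q_{ab}\,U_{be}\,\mathbf U=\mathbf U\sum_fU_{af}\,\mathsf T_{fe}.\tag{7}$$

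The element $\sum_aU_{af}U_{ae}^*$ is $C$-invariant, hence scalar. Taking its trace shows that it equals $\delta_{ef}$. Multiply (7) on the right by $U_{ae}^*$ and sum over $a$ and $e$. We get
$$\mathbf U\,\mathfrak t(u)=\sum_{a,b}\mathsf T^q_{ab}(u)\sum_eU_{be}\,\mathbf U\,U_{ae}^*.$$

The matrices $\pi(g)$ form an orthonormal basis of $M$, and (1) gives
$$\sum_eU_{be}\,\pi(g)\,U_{ae}^*=g_{ba}\,\pi(g).$$
Therefore $\mathbf U$ intertwines $\mathfrak t(u)$ with the operator
$$v\otimes\pi(g)\longmapsto \operatorname{tr}_0\big(g_0\mathsf T^q(u)\big)v\otimes\pi(g).$$

A $C$-invariant vector $\sum_g v_g\otimes\pi(g)$ is determined by its coefficients at the conjugacy class representatives, and these are arbitrary elements of the spaces $\mathcal H_g$. Rescaling each by the square root of its class size gives the required unitary. ∎
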